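\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sD}{\mathsf D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sft}{\mathsf t}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\lw}{\lambda_{\mathrm w}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Var}{Var}

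\title{The logarithmic law of prewetting in the 3d Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nearest-neighbor Ising model in a half-space of $\Z^d$, $d\ge3$. The wall is completely wet by the $+$ phase, and a bulk field $-h<0$ makes this phase unstable. For every $\beta>\bc$, we prove that the film covering the wall has thickness of order $\log(1/h)$ as $h\downarrow0$, and that the singular part of the wall free energy is of order $h\log(1/h)$. Both statements follow from the exponential convergence of the surface tension of a slab to its bulk value. The argument applies whether the interface is rigid or rough. Its main tool is a Gaussian domination inequality for nonlinear functions of a column of spins.
\end{abstract}

\maketitle

\section{The model and the result}

\subsection{Introduction}

A wall that prefers one of two coexisting phases strongly enough is covered by an infinitely thick layer of that phase. This is \emph{complete wetting}. If a field of strength $h$ makes the preferred phase unstable, the layer shrinks to a film of finite thickness, which diverges as $h\downarrow0$. The rate of divergence measures the force with which the wall repels the interface. For short-range interactions, the thickness is predicted to be of order $h^{-1/3}$ in two dimensions and of order $\log(1/h)$ in three; see \cite{PSW,Dietrich}.

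In the planar Ising model this \emph{prewetting} problem is well understood at all subcritical temperatures. The exponent $1/3$ was computed for a solvable interface model in \cite{AS}. For the Ising model itself it was obtained up to logarithms by Velenik \cite{Vel}, and without them by Ganguly and Gheissari \cite{GG}. Ioffe, Ott, Shlosman and Velenik \cite{IOSV} proved that the rescaled interface converges to a Ferrari--Spohn diffusion. These works use the fact that the interface is a line; in \cite{IOSV} it is coupled with a directed random walk.

Much less is known in three dimensions; see the survey \cite{IV}. Fr\"ohlich and Pfister \cite{FP1,FP2} identified the regime of complete wetting at all temperatures by means of correlation inequalities. Quantitative results have required either very low temperature or an effective model. At low temperature the film grows through layering transitions, studied in \cite{FP2,Basuev} for the Ising model and in \cite{DM,CM} for the solid-on-solid model. For entropic repulsion in the same regime, see \cite{HZ,CGL}. The logarithmic law for two-dimensional gradient fields with convex interaction is proved in \cite{Vel}. The low-temperature methods start from a rigid interface. The three-dimensional Ising interface, however, is expected to be rough on an interval of temperatures below the critical one, and no representation comparable to the planar random walk is available there. (In dimensions $d\ge4$, the absence of roughening is the subject of the recent preprint \cite{JL}.)

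In this paper we prove the logarithmic law in every dimension $d\ge3$ and at every subcritical temperature. To our knowledge, an upper bound of the correct order was not previously known for the three-dimensional model outside the low-temperature regime.

\subsection{The model}

Fix $d\ge3$ and $\beta>\bc$. We write sites as $x=(u,z)$, with $u\in\Z^{d-1}$, and call $z$ the \emph{layer} of $x$. Distances are measured in the supremum norm, and $B_n=\{-n,\dots,n\}^d$. Let $m(h)$ be the magnetization of the $+$ state on $\Z^d$ in the field $h\ge0$, and let $m^*=m(0)>0$.

For $\star\in\{+,-\}$, consider the Hamiltonian
\[
-\beta\sum_{\{x,y\}}\sigma_x\sigma_y-\lambda\sum_{x\text{ in layer }1}\sigma_x-h\sum_x\sigma_x
\]
in the box $\{-N,\dots,N\}^{d-1}\times\{1,\dots,L\}$. The first sum is over the edges of the half-space $\{z\ge1\}$ that meet the box, and the spins outside the box equal $\star$. Let $Z^\star_{N,L;\lambda,h}$ be the partition function, and let $\langle\cdot\rangle^\star_{\lambda,h}$ be the limit of the Gibbs measures as $N,L\to\infty$.

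From now on $\lambda,h\ge0$. We are interested in the profile
\[
M_z=M_z(\lambda,h)=\langle\sigma_{(0,z)}\rangle^-_{\lambda,-h},
\]
for which the wall favors $+$ and the bulk favors $-$. The value $\lambda=\beta$ corresponds to a $+$ boundary condition on layer $0$. After a global spin flip, this is the geometry of \cite{IOSV}. The \emph{thickness} of the film and the \emph{adsorption} are
\[
\ell(h)=\sup\{z:M_z\ge0\},\qquad \Gamma(h)=\sum_{z\ge1}\bigl(M_z+m(h)\bigr).
\]
The \emph{wall free energies} of a slab and of the half-space are
\[
\theta_L(\lambda,h)=\lim_{N\to\infty}\frac1{(2N+1)^{d-1}}\log\frac{Z^+_{N,L;\lambda,h}}{Z^-_{N,L;\lambda,-h}},\qquad
\theta(\lambda,h)=\lim_{L\to\infty}\theta_L(\lambda,h).
\]
The quantity $\tau_L=\theta_L(\beta,0)$ is the free energy of an interface confined between a $+$ wall and a $-$ wall. It decreases to the surface tension $\tau$ \cite{FP1,FP2,MMR}. The function $\theta(\cdot,0)$ is nondecreasing and equals $\tau$ on $[\beta,\infty)$; see Section~\ref{sec:dup}. As in \cite{FP2}, the regime of complete wetting is $\lambda\ge\lw$, where
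\[
\lw=\min\{\lambda\ge0:\theta(\lambda,0)=\tau\}\le\beta .
\]

\subsection{The main results}

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\beta>\bc$, and assume that $\lambda>\lw$ or $\lambda=\beta$. There are $c,C>0$ such that, for all $h\in(0,\frac12]$ and $z\ge1$,
\begin{align}
|M_z-m(h)|&\le C\e^{-cz}+\sqrt h\,\e^{Cz},\label{eq:near}\\
|M_z+m(h)|&\le Ch^{-1}\e^{-cz}.\label{eq:far}
\end{align}
Moreover, for all small enough $h>0$, each of the three quantities
\[
\ell(h),\qquad\Gamma(h),\qquad h^{-1}\bigl(\theta(\lambda,h)-\tau\bigr)
\]
lies between $c\log(1/h)$ and $C\log(1/h)$.
\end{theorem}

Thus the unstable phase extends up to a small multiple of $\log(1/h)$, and the stable phase is reached exponentially fast beyond a large multiple. The theorem is deduced from the following estimate at phase coexistence.

\begin{theorem}\label{thm:slab}
Let $d\ge3$ and $\beta>\bc$. There are $c,C>0$ such that, for all $L\ge1$,
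\[
\e^{-CL}\le\tau_L-\tau\le C\e^{-cL}.
\]
\end{theorem}

\begin{remark}
The upper bound in Theorem~\ref{thm:slab} is the heart of the matter. It says that the walls repel the interface with a force of short range. Balancing $\tau_L-\tau$ against the cost $hL$ of the unstable phase gives $L\asymp\log(1/h)$. For a random walk the cost of confinement is $L^{-2}$, and the same balance gives $h^{-1/3}$.
\end{remark}

\subsection{Structure of the proof}

We work in a slab of height $L$ with a $+$ bottom and a $-$ top. Its base is a torus of side $N\approx\e^{\kappa L}$, with $\kappa$ small, so that free energies per unit area are exponentially close to their limits. The goal is to show that, with probability at least $1/3$, the interface stays out of the lowest quarter of the slab. The bottom wall can then be raised at an exponentially small cost per unit area.

\subsubsection*{Gaussian domination for nonlinear observables}
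The inequality of Fr\"ohlich, Simon and Spencer \cite{FSS} controls linear functions of the spins. Applied to the magnetization of a column, it bounds the fluctuations of the interface by those of a Gaussian field of stiffness $1/L$, because all $L$ spins of the column contribute. For $d=3$, a displacement of order $L$ then has probability at most $\e^{-cL/\log N}$, which is of no use when $\log N\approx\kappa L$. Section~\ref{sec:GD} gives an inequality that applies to any function of a \emph{noisy copy} of the column. Its constant is governed by the squared difference between the values of this function on neighboring columns.

\subsubsection*{A height function that ignores the bulk}
In Section~\ref{sec:height} we construct such a function by repeated averaging and truncation. It approximates the height of the interface, and its increments are of order one even in the presence of overhangs. This gives a stiffness independent of $L$. The multiscale analysis is in the spirit of hierarchical error correction \cite{Gacs} and of cascading events \cite{Sznitman}.

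\subsubsection*{Absence of thin fingers}
The height function does not detect thin protrusions of the $-$ phase. In Section~\ref{sec:fingers} we show that, up to an exponentially small probability, the random-cluster component of the top wall has positive density around each of its points. The proof combines the density estimate for minimal surfaces with cutting along a small section, as in \cite{Bod99}.

\subsubsection*{Moving the wall}
Section~\ref{sec:proof} puts these estimates together. The wall is raised by interpolating in a field on one layer; a related interpolation appears in \cite{Bod05}. Theorem~\ref{thm:main} then follows by correlation inequalities of the kind used in \cite{FP2}.

\subsection{Open problems}
\begin{itemize}
\item We determine the order of $\ell(h)$ only. Does $\ell(h)/\log(1/h)$ converge?
\item At $\lambda=\lw$ our upper bounds remain valid, but the proof of the lower bounds does not cover this point in general.
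\item For $d=3$ the film should grow by jumps below the roughening temperature and continuously above it. Our method does not distinguish the two regimes.
\end{itemize}

\section{Correlation inequalities; random-cluster representation}

We use the Griffiths, FKG and GHS inequalities and the Edwards--Sokal coupling freely; see \cite{FV,Grimmett}. Constants $c,C$ may depend on $d$, $\beta$, $\lambda$ and on parameters already fixed, but never on $N$, $L$ or $h$.

\subsection{Duplicated systems}\label{sec:dup}

Take two independent copies $\sigma,\sigma'$ of a finite ferromagnet, in fields $\mathbf a+\mathbf b$ and $\mathbf a-\mathbf b$, where $\mathbf a,\mathbf b\ge0$ may depend on the site. Let $\sfs_x$ and $\sft_x$ be the expectations of $(\sigma_x+\sigma'_x)/2$ and $(\sigma_x-\sigma'_x)/2$. The inequalities of Lebowitz \cite{Leb} state that
\begin{equation}\label{eq:leb}
\begin{gathered}
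\sfs_x\ge0\text{ is nondecreasing in $\mathbf a$ and nonincreasing in $\mathbf b$},\\
\sft_x\ge0\text{ is nondecreasing in $\mathbf b$ and nonincreasing in $\mathbf a$}.
\end{gathered}
\end{equation}
(Given the set $\{\sigma\ne\sigma'\}$, the two families of variables are independent ferromagnets on complementary sets, and the law of this set satisfies the FKG lattice condition.)

We apply this to the two measures in the definition of $\theta_L$. The field $\mathbf a$ is the wall field $\lambda$, and $\mathbf b$ consists of $h$ and the boundary condition. Write $\sfs^L_z,\sft^L_z$ for the values on layer $z$ in the limit $N\to\infty$. Enlarging the box amounts to decreasing $\mathbf b$. Hence $\sfs_z^L\uparrow\sfs_z$ and $\sft_z^L\downarrow\sft_z$ as $L\to\infty$, where
\[
\sfs_z-\sft_z=M_z,\qquad \sfs_z+\sft_z=m_z^+:=\langle\sigma_{(0,z)}\rangle^+_{\lambda,h}.
\]
Differentiating the partition functions gives
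\begin{equation}\label{eq:int}
\theta_L(\lambda,h)=2\int_0^\lambda\sft_1^L(\lambda',h)\,\dd\lambda'
=\theta_L(\lambda,0)+2\int_0^h\sum_{z\le L}\sfs^L_z(\lambda,h')\,\dd h'.
\end{equation}
Thus $\theta_L\downarrow\theta$, and by monotone convergence \eqref{eq:int} also holds for $L=\infty$. Letting $\lambda\to\infty$ freezes the first layer, so
\begin{equation}\label{eq:freeze}
\theta_L(\lambda,0)\le\theta_L(\infty,0)=\tau_{L-1}.
\end{equation}
In particular $\theta(\lambda,0)\le\tau$, with equality for $\lambda\ge\beta$.

The expectation of $\sigma_x$ is that of the hyperbolic tangent of the local field at $x$. Under a monotone coupling of the two copies, this gives, for $h\le1$ and $L\le\infty$,
\begin{equation}\label{eq:harnack}
\sft^L_z\ge c\,\sft^L_{z+1}\qquad(1\le z\le L),
\end{equation}
with the convention $\sft^L_{L+1}=1$.

\subsection{The pure phases}

Let $\phi^\xi_B$ be the random-cluster measure in $B$ with $q=2$, $p=1-\e^{-2\beta}$ and boundary condition $\xi$; the free and wired conditions are $\xi=0,1$. A translate of $B_n$ is \emph{$g$-regular} if the configuration restricted to it has a cluster meeting every sub-box of side $g$, and all its other clusters have diameter less than $g$. We call that cluster the \emph{giant}. The following facts hold for all $d\ge3$ and $\beta>\bc$.
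\begin{enumerate}[label=$\mathsf F_\arabic*$:,ref=$\mathsf F_\arabic*$]
\item\label{F1} For $g=n/10$ and for $g=\sqrt n$, one has $\sup_\xi\phi^\xi_{B_{2n}}(B_n\text{ is not $g$-regular})\le C\e^{-cg}$. This is \cite[Theorem~3.1]{Pis} combined with \cite{Bod05}.
\item\label{F2} For $\xi\in\{0,1\}$, one has $|\phi^\xi_{B_{4n}}(0\leftrightarrow\partial B_n)-m^*|\le C\e^{-cn}$. This follows from ratio weak mixing \cite[Corollary~1.4]{DGR} and the exponential decay of the radius of finite clusters, recalled in \cite[Section~1.2]{DGR}.
\end{enumerate}

\begin{lemma}\label{lem:pure}
At zero field, $\langle\sigma_0\rangle^+_{B_n}\le m^*+C\e^{-cn}$. Consider also a slab with $+$ boundary condition on one side and free boundary condition on the other. Its base is $\Z^{d-1}$, or a torus of side at least ten times its height. If $x$ is at distance $n$ from the free side, then $\langle\sigma_x\rangle\ge m^*-C\e^{-cn}$.
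\end{lemma}

\begin{proof}
The first claim follows from \ref{F2}. For the second, suppose that the $+$ side is on top. By FKG, $\langle\sigma_x\rangle$ is at least the probability that $x$ is connected to the plane of that side, under the free measure of a slab extended far beyond it. Consider the boxes $x+ie_d+B_{r_i}$, with $r_i=\lfloor(n+i)/3\rfloor$, for $i=0,1,\dots$ until their center reaches this plane. By \ref{F1} and \ref{F2}, with probability at least $m^*-C\e^{-cn}$, every such box is $(r_i/10)$-regular and $x$ is connected to distance $r_0/4$. Then $x$ belongs to the first giant, consecutive giants intersect, and the last one crosses the plane.
\end{proof}

By Griffiths' inequalities, for $z\ge2$, both $m_z^+(\lambda,h)$ and $m(h)$ lie between $m_z^+(0,h)$ and $m_z^+(\infty,h)$. By GHS, the difference of the last two is largest at $h=0$. Lemma~\ref{lem:pure} therefore gives, uniformly in $\lambda,h\ge0$,
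\begin{equation}\label{eq:plus}
|m_z^+-m(h)|\le C\e^{-cz}.
\end{equation}

\subsection{The periodic slab}

Let $\T=(\Z/N\Z)^{d-1}$, where $N\ge10L$ is a power of two, and let $\Lambda=\T\times\{1,\dots,L\}$. Denote by $\mu^{++}$ and $\mu^{+-}$ the zero-field measures on $\Lambda$ with $+$ spins on layer $0$ and with $+$, respectively $-$, spins on layer $L+1$. Clearly
\begin{equation}\label{eq:density}
\mu^{+-}\le\e^{4\beta|\T|}\mu^{++}.
\end{equation}

Let $\phi_L$ be the random-cluster measure with these two layers wired together. Let $\cC$ be the set of sites joined to layer $L+1$ by an open path, and let $\cD$ be the event that $\cC$ does not meet layer $0$. Then $\phi_L(\cD)$ is the ratio of the partition functions of $\mu^{+-}$ and $\mu^{++}$. Cutting the slab into pieces of lateral size $N$ shows that
\begin{equation}\label{eq:finite}
\Bigl|\tau_L+\frac1{|\T|}\log\phi_L(\cD)\Bigr|\le\frac{CL}N .
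\end{equation}

We write $\bP,\bE$ for the Edwards--Sokal coupling of $\mu^{+-}$ with $\phi_L(\cdot\,|\,\cD)$. The spins of $\cC$ equal $-1$. Given $\cC$, the edges not touching $\cC$ follow an unconditioned random-cluster measure. The spins outside $\cC$ form an Ising model with $+$ boundary condition on layer $0$ and free boundary condition along $\cC$.

\section{Gaussian domination for nonlinear observables}\label{sec:GD}

Let $S_u=(\sigma_{(u,z)})_{1\le z\le L}$ be the column above $u\in\T$. Set
\[
a=\tanh\beta,\qquad\bar\gamma=(1+a)^2/a,\qquad\rho=(1+\bar\gamma)^{-1/2}.
\]
Given the spins, let the variables $Y_{(u,z)}\in\{\pm1\}$ be independent with means $\rho\sigma_{(u,z)}$. We include them in $\bP$, and we write $Y_u$ for the noisy copy of $S_u$.

For a function $f:\{\pm1\}^L\to\mathbb R$ and an edge $e=(u,u')$ of $\T$, with $u'=u+e_i$, define
\[
H_u=H(S_u)=\bE[f(Y_u)\,|\,S_u],\qquad\nabla_eH=H_u-H_{u'},\qquad\Delta_e=|f(Y_u)-f(Y_{u'})|.
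\]
Writing $V(S_u)=\Var(f(Y_u)\,|\,S_u)$, we have
\begin{equation}\label{eq:delta}
\bE[\Delta_e^2\,|\,\sigma]=V(S_u)+V(S_{u'})+(\nabla_eH)^2 .
\end{equation}

\begin{proposition}\label{prop:GD}
For any $f$ and any real numbers $(v_e)$, with $w_u=\max_i|v_{(u,u+e_i)}|$,
\[
\bE\prod_e(1+v_e\nabla_eH)\le\prod_{u\in\T}\Bigl(\bE\exp\Bigl\{w_u^2\sum_e\Delta_e^2\Bigr\}\Bigr)^{1/|\T|}.
\]
\end{proposition}

Neighboring columns interact through the positive definite matrix $\sQ(S,S')=\prod_z\frac12(1+aS_zS'_z)$. Regard $H$ as a diagonal matrix, and let $\sD=H\sQ-\sQ H$. This matrix is antisymmetric, and
\[
(\sQ+v\sD)(S,S')=\sQ(S,S')\bigl(1+v(H(S)-H(S'))\bigr).
\]
The reason for adding noise is the following pointwise bound.

\begin{lemma}\label{lem:symbol}
Define $\sR$ by $(\sD\sQ^{-1}\sD^{\mathsf T})(S,S')=\sQ(S,S')\sR(S,S')$. Then
\[
|\sR(S,S')|\le V(S)+V(S')+(H(S)-H(S'))^2 .
\]
\end{lemma}

\begin{proof}
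We have
\begin{equation}\label{eq:expand}
\sD\sQ^{-1}\sD^{\mathsf T}=\sQ H\sQ^{-1}H\sQ+H\sQ H-H^2\sQ-\sQ H^2 .
\end{equation}
Consider first a single site, with $\mathsf q(s,s')=\frac12(1+ass')$ and functions $F(s)=F_0+F_1s$, $G(s)=G_0+G_1s$. We claim that
\[
\frac{(\mathsf qF\mathsf q^{-1}G\mathsf q)(s,s')}{\mathsf q(s,s')}=F(s')G(s)+\gamma(s,s')F_1G_1,
\qquad\gamma(s,s')=\frac{(1-a^2)(1-ass')}{a(1+ass')}.
\]
This is clear if $F$ or $G$ is constant. If $F(s)=G(s)=s$, the operator $\mathsf qF\mathsf q^{-1}G\mathsf q$ multiplies the functions $1$ and $s$ by $1/a$ and $a^2$. Its kernel is then $\frac12(1/a+a^2ss')$, which gives the formula. Note that $0<\gamma\le\bar\gamma$.

Extend functions of a column multilinearly to $\mathbb R^L$, and let $\partial_A=\prod_{z\in A}\partial_z$. Taking tensor products and using bilinearity, we obtain
\[
\frac{(\sQ H\sQ^{-1}H\sQ)(S,S')}{\sQ(S,S')}=\sum_{A\subset\{1,\dots,L\}}\partial_AH(S)\,\partial_AH(S')\prod_{z\in A}\gamma(S_z,S'_z).
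\]
The term $A=\varnothing$ and the last three terms of \eqref{eq:expand} add up to $-(H(S)-H(S'))^2$.

To bound the other terms we use the usual Fourier expansion for the noise operator \cite{OD}. We have $H(S)=f(\rho S)$. Taylor's formula for $f$ at $\rho S$ expands $f(Y)$ in products of the variables $Y_z-\rho S_z$, which are independent and centered, with variance $1-\rho^2$. Hence
\[
V(S)=\sum_{A\ne\varnothing}(1-\rho^2)^{|A|}\bigl(\partial_Af(\rho S)\bigr)^2=\sum_{A\neq\varnothing}\bar\gamma^{|A|}\bigl(\partial_AH(S)\bigr)^2 .
\]
By Cauchy--Schwarz, the terms with $A\ne\varnothing$ contribute at most $\sqrt{V(S)V(S')}$ in absolute value.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:GD}]
We use the reflection argument behind the chessboard estimate \cite{FILS}. A \emph{decoration} of a site $u$ is a choice of matrices $\sA_{u,\pm i}$, one for each of its $2(d-1)$ half-edges. Given decorations of all sites, let $\mathcal Z$ be the partition function in which the edge $(u,u+e_i)$ carries the kernel $\sA_{u,+i}\sA_{u+e_i,-i}^{\mathsf T}$. The weight of each column, which accounts for the vertical couplings and the two walls, is unchanged.

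Cut the torus into two halves through the midpoints of edges. Summing over the spins in each half writes $\mathcal Z$ as a scalar product, indexed by the inner matrix indices of the cut edges. By Cauchy--Schwarz, $|\mathcal Z|$ is at most the geometric mean of the two partition functions obtained by reflecting one half onto the other. Since $N$ is a power of two, we may iterate, halving the reflected region each time. This gives
\[
|\mathcal Z|\le\prod_u\mathcal Z_u^{1/|\T|},
\]
where $\mathcal Z_u$ is obtained by spreading the decoration of $u$ over $\T$ by reflections.

Choose $\sA_{u,+i}=(\sQ+v_{(u,u+e_i)}\sD)\sQ^{-1/2}$ and $\sA_{u,-i}=\sQ^{1/2}$. Then $\mathcal Z$, divided by the undeformed partition function, is the left-hand side of the proposition. In $\mathcal Z_u$, each edge carries either $\sQ$ or, for some $|v|\le w_u$,
\[
(\sQ+v\sD)\sQ^{-1}(\sQ-v\sD)=\sQ+v^2\sD\sQ^{-1}\sD^{\mathsf T}.
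\]
There is no term of first order in $v$. By Lemma~\ref{lem:symbol} and \eqref{eq:delta}, the normalized value of $\mathcal Z_u$ is at most $\bE\exp\{w_u^2\sum_e\bE[\Delta_e^2\,|\,\sigma]\}$. Jensen's inequality concludes the proof.
\end{proof}

\section{A height function that ignores the bulk}\label{sec:height}

\subsection{Construction}

Fix $\eta\in(0,m^*/2)$ and a power of two $b\ge20/\eta$. Set
\[
b_j=2^jb,\qquad n_0=1,\qquad n_j=b_1\cdots b_j,\qquad J=\lceil\log_2\log L\rceil .
\]
Note that $n_J=L^{o(1)}$. Let $K$ be a power of two, large enough in terms of $\eta$ and $b$, but independent of $L$. Throughout, $L$ is large.

A \emph{window} $W$ is a set of $Kn$ consecutive layers contained in $[L/5,4L/5]$, where $n$ is a multiple of $n_J$. It divides each column into $n$ \emph{segments} of length $K$. Let $\clip$ denote the projection of $\mathbb R$ onto $[-1,1]$. If $\bar Y_i$ is the average of $Y$ over the $i$th segment, the \emph{symbol} of this segment is
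\[
y_i=\clip\Bigl(\frac{\bar Y_i}{\rho(m^*-\eta)}\Bigr).
\]
Group the segments into consecutive intervals of $n_j$ segments, called intervals of level $j$. Each has $b_j$ children of level $j-1$. At level $0$ put $X_{\{i\}}=y_i$. For an interval $I$ of level $j\ge1$, put
\[
X_I=\clip\Bigl(\frac1{b_j-20}\sum_{I'\text{ child of }I}X_{I'}\Bigr),
\qquad\text{and let}\qquad
f=n_J\sum_{I\text{ of level }J}X_I .
\]
From now on $H$ and $\Delta_e$ are those associated with this $f$. The function $f$ is odd, it is invariant under reversal of the window, and $|f|\le n$.

The value $X_I$ differs from the average over its children by at most $20/b_j$. Since $\sum_{j\ge1}20/b_j\le\eta$,
\begin{equation}\label{eq:linear}
\Bigl|f-\sum_iy_i\Bigr|\le\eta n .
\end{equation}
Let $\bar\sigma_i$ be the average spin in the $i$th segment. The conditional variance of $\bar Y_i/\rho$ is at most $1/(\rho^2K)$. Also, $\clip(t/m)\le1-m+t$ for $t\ge-1$ and $m\in(0,1]$. Hence $\bE[y_i\,|\,\sigma]\le1-m^*+\bar\sigma_i+2\eta$ for large $K$, and therefore
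\begin{equation}\label{eq:deficit}
\frac{H_u}n\le1-m^*+3\eta+\frac1{Kn}\sum_{z\in W}\sigma_{(u,z)} .
\end{equation}

\subsection{Good blocks and good cubes}\label{sec:blocks}

In this subsection we use the Edwards--Sokal coupling for $\mu^{++}$, together with the noise. We denote it by $\bP^{++}$. Shift the coordinates so that segments start at multiples of $K$, and continue the division into segments beyond the window.

\emph{Blocks} are indexed by the sites $x$ of the lattice rescaled by $K$. The block $x$ is \emph{good} if
\begin{enumerate}[label=(\alph*)]
\item the box $Kx+B_{2K}$ is $\sqrt{2K}$-regular;
\item the symbols of the two segments starting at $Kx$ and at $Kx+e_1$ both equal the spin of the giant of this box.
\end{enumerate}
This spin is the \emph{sign} of the block. The giants of neighboring good blocks intersect, so such blocks have the same sign.

\begin{lemma}\label{lem:block}
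There are numbers $p_K\to0$ with the following property. Given the states (good or bad) of any family of blocks at distance at least $10$ from $x$, the block $x$ is bad with probability at most $p_K$.
\end{lemma}

Partition the blocks into nested \emph{cubes} of side $n_j$, compatibly with the intervals of level $j$. Cubes of level $0$ are blocks. Distances between cubes of level $j$ are measured in units of $n_j$, between their centers. Let $Q^+$ be the union of a cube $Q$ and the $3^d-1$ cubes of the same level around it. A cube $Q$ of level $j\ge1$ is \emph{bad} if $Q^+$ contains two bad cubes of level $j-1$ at distance at least $10$. Otherwise it is good.

We define signs inductively, in such a way that neighboring good cubes have the same sign. If $Q$ is good, all bad cubes of level $j-1$ in $Q^+$ lie in a box of side $10$. The complement of this box in $Q^+$ is connected, so its cubes have a common sign. This is the sign of $Q$. If $Q'$ is a good neighbor of $Q$, then $Q\subset Q^+\cap(Q')^+$, and $Q$ has subcubes outside both exceptional boxes. Thus the two signs agree.

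Consider the two columns above an edge $e=(Ku,Ku+e_1)$. \emph{If an interval $I$ lies in a good cube, then in both columns $X_I$ equals the sign of that cube.} This holds at level $0$ by definition. At level $j$, all but at most $10$ children of $I$ lie in good cubes of that sign. The sum over the children, multiplied by the sign, is then at least $b_j-20$.

Let $\cU$ be the set of blocks in the window such that the cubes of levels $0,1,\dots,J$ containing them are all bad. The function $\clip$ is $1$-Lipschitz and $\prod_jb_j/(b_j-20)\le2$. Descending the tree of intervals, and stopping at good cubes, we obtain
\begin{equation}\label{eq:U}
\Delta_e\le4\,\#\{\text{blocks of $\cU$ above }u\}.
\end{equation}

\begin{lemma}\label{lem:count}
If $K$ is large enough, then $\bE^{++}\e^{|\cU|}\le2\e^{|\T|}$.
\end{lemma}

Lemmas~\ref{lem:block} and~\ref{lem:count} are proved in Appendix~\ref{app}. The point of the second one is that its right-hand side does not involve $L$.

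\subsection{Fluctuations of the height}

We return to the measure $\bP$.

\begin{lemma}\label{lem:grad}
There are $c,C>0$ such that, for every window and all $t_e\in[0,c/n]$,
\[
\bE\exp\Bigl\{\sum_et_e\Delta_e^2\Bigr\}\le\exp\Bigl\{C\sum_et_e\Bigr\}.
\]
\end{lemma}

\begin{proof}
The edges of $\T$ split into $(d-1)K^{d-1}$ families, each equivalent by symmetry to the family $\{(Ku,Ku+e_1)\}_u$. By \eqref{eq:U}, Lemma~\ref{lem:count}, H\"older's inequality and \eqref{eq:density}, there is $c_0>0$ such that
\[
\bE\exp\Bigl\{c_0\sum_e\Delta_e\Bigr\}\le\e^{C|\T|}.
\]

The field $(S_u,Y_u)_{u\in\T}$ is reflection positive with respect to planes through sites. Put $c_1=2^{2-d}c_0$. To each unit cell of $\T$ attach the function $\exp\{c_1\sum\Delta_e\}$, the sum being over the edges of the cell. Each edge lies in $2^{d-2}$ cells. The chessboard estimate (\cite{FILS}, \cite[Chapter~10]{FV}) therefore gives
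\begin{equation}\label{eq:chess}
\bE\exp\Bigl\{c_1\sum_{e\in A}\Delta_e\Bigr\}\le C^{|A|}\qquad\text{for every set $A$ of edges}.
\end{equation}
Since $\Delta_e\le2n$, for $t\le c_1/(4n)$ we have
\[
\e^{t\Delta_e^2}\le1+t\Delta_e^2\e^{c_1\Delta_e/2}\le1+Ct\,\e^{c_1\Delta_e}.
\]
Expand the product over $e$ and apply \eqref{eq:chess} to each term.
\end{proof}

For $U\subset\T$, let $\bar H_U$ be the average of $H_u$ over $u\in U$, and let $\bar H=\bar H_\T$.

\begin{proposition}\label{prop:height}
There are $c,C>0$ such that, for every window, every cube $U\subset\T$ of side $r\ge1$ and all $|\alpha|\le cr/n$,
\[
\bE\exp\{\alpha(\bar H_U-\bar H)\}\le\exp\{C\alpha^2\log N\}.
\]
\end{proposition}

\begin{proof}
Take $U=[0,r)^{d-1}$. If $s\le s'\le2s$, the uniform measure on $[0,s)^{d-1}$ can be transported to the uniform measure on $[0,s')^{d-1}$ one coordinate at a time. The resulting flow is supported in the larger cube and is at most $s^{2-d}$ on each edge. Adding such flows along the scales $r,2r,4r,\dots,N$, we obtain $(v_e)$ with
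\[
\sum_ev_e\nabla_eH=\bar H_U-\bar H,\qquad|v_{(u,u+e_i)}|\le C\max(r,|u|)^{2-d}.
\]
Since $d\ge3$, we have $\max_e|v_e|\le C/r$ and $\sum_ev_e^2\le C\log N$.

Put $x_e=\alpha v_e\nabla_eH$. If $c$ is small, then $|x_e|\le1/4$, and so $\e^{2x_e}\le(1+2x_e)\e^{4x_e^2}$. By Cauchy--Schwarz,
\[
\Bigl(\bE\,\e^{\sum_ex_e}\Bigr)^2\le\bE\prod_e(1+2x_e)\;\cdot\;\bE\,\e^{4\sum_ex_e^2}.
\]
Apply Proposition~\ref{prop:GD} to the first factor, and \eqref{eq:delta} with Jensen's inequality to the second. All coefficients of $\Delta_e^2$ that arise are at most $Cc^2/n^2$. By Lemma~\ref{lem:grad}, both factors are then at most $\exp\{C\alpha^2\sum_ev_e^2\}$.
\end{proof}

Letting $\alpha\to0$ in the case $r=1$, and using \eqref{eq:delta} and \eqref{eq:chess}, we also obtain
\begin{equation}\label{eq:var}
\bE\bigl(f(Y_u)-\bar H\bigr)^2\le C\log N .
\end{equation}

\section{Absence of thin fingers}\label{sec:fingers}

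This section does not use the height function. In particular, the constant $\varepsilon$ below depends only on $d$ and $\beta$.

\begin{proposition}\label{prop:fingers}
There are $\varepsilon\in(0,m^*)$ and $c,C>0$ such that, whenever $x+B_R\subset\Lambda$,
\[
\bP\bigl(x\in\cC,\ |\cC\cap(x+B_R)|<\varepsilon(4R)^d\bigr)\le C\e^{-cR}.
\]
\end{proposition}

\begin{proof}
Take $x$ as the origin, and assume that $x\in\cC$ and that $R$ is large. We shall choose first a large integer $k$ and then a small $\delta_0>0$. Tile space by the cells $ki+[0,k)^d$, $i\in\Z^d$, and let
\[
F=\{i:\operatorname{dist}(ki,\cC)\le10k\},\qquad M=\lfloor R/(4k)\rfloor .
\]
For a multiple $r$ of $20$ in $[M,2M]$, let $A_r$ be the nearest-neighbor component of $0$ in $F\cap B_r$. An open path from $x$ to the top shows that $A_r$ reaches $\partial B_r$. Let $\Sigma_r$ be the set of sites of $A_r$ adjacent to the infinite component of $\Z^d\setminus A_r$. It is $*$-connected (see \cite[Lemma~2.1]{DP} or \cite{Timar}), and it contains $A_r\cap\partial B_r$. It is at least as large as every coordinate projection of $A_r$. Together with the Loomis--Whitney inequality, this gives
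\begin{equation}\label{eq:iso}
|\Sigma_r|\ge\max\bigl(M,|A_r|^{(d-1)/d}\bigr).
\end{equation}

\smallskip\noindent\textsc{Step 1: large sections imply positive density.}
Suppose that $|A_r\setminus B_{r-20}|\ge\delta_0|\Sigma_r|$ for every such $r$. Since $A_{r-20}\subset A_r\cap B_{r-20}$, we have $|A_r|-|A_{r-20}|\ge\delta_0|A_r|^{(d-1)/d}$. Hence $|A_r|^{1/d}-|A_{r-20}|^{1/d}\ge\delta_0/d$, and the last of these sets has at least $c(\delta_0M)^d$ sites. Each point of $\cC$ accounts for at most $21^d$ sites of $F$. Thus $|\cC\cap B_R|\ge\varepsilon(4R)^d$ for some $\varepsilon=\varepsilon(k,\delta_0)>0$.

\smallskip\noindent\textsc{Step 2: a small section produces many irregular boxes.}
Suppose instead that $|A_r\setminus B_{r-20}|<\delta_0m$ for some $r$, where $m=|\Sigma_r|$. At least $m/2$ sites of $\Sigma_r$ lie in $B_{r-20}$. By a fixed rule, select among them $t=\lceil m/(2\cdot80^d)\rceil$ sites $i_1,\dots,i_t$ at mutual distance at least $40$. Choose $y_l\in\cC$ with $|y_l-ki_l|\le10k$. The boxes $y_l+B_{8k}$ are disjoint.

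Each $i_l$ has a neighbor $i'\notin F$. There is a site $y'$ with $|y'-y_l|\le2k$ and $|y'-ki'|\le9k$, and the box $y'+B_k$ does not meet $\cC$. It follows that $y_l+B_{4k}$ is not $(4k/10)$-regular. Indeed, otherwise $\cC$ would contain its giant, which meets $y'+B_k$.

\smallskip\noindent\textsc{Step 3: cutting.}
Fix $r$, $\Sigma_r$ and $y_1,\dots,y_t$. Close all edges that touch a cell indexed by $\Sigma_r\cap\partial B_r$. There are at most $2dk^d\delta_0m$ of them. This operation preserves $\cD$ and leaves the boxes $y_l+B_{8k}$ unchanged.

In the new configuration, none of these boxes is connected to the top. To see this, suppose that an open path joins $w\in y_l+B_{8k}$ to the top. This path lies in the original cluster $\cC$, so the indices of its cells form a nearest-neighbor path in $F$. The indices $i$ with $|ki-y_l|\le10k$ form a connected subset of $F\cap B_r$, containing $i_l$ and the index of $w$. Hence the path starts in $A_r$ and stays there until it enters a cell indexed by $A_r\cap\partial B_r$. All edges at that cell have been closed, which is a contradiction.

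Given that $\cC$ avoids the $t$ disjoint boxes, and given $\cC$, we can apply \ref{F1} in each box in turn. Together with finite energy, this bounds the probability of the original event by
\[
C^{k^d\delta_0m}\,(C\e^{-ck})^t ,
\]
with constants independent of $k$ and $\delta_0$. There are at most $(4M+1)^dC^m$ choices for $\Sigma_r$, and $(21k)^{dt}$ choices for the points $y_l$. Take $k$ large and then $\delta_0$ small. The total for given $r$ and $m$ is then at most $(4M+1)^d\e^{-m}$. Summing over $r$ and over $m\ge M$ completes the proof.
\end{proof}

A positive density of $\cC$ lowers the magnetization.

\begin{lemma}\label{lem:dense}
For every large enough cube $B\subset\Lambda$,
\[
\bP\Bigl(|\cC\cap B|\ge\varepsilon|B|,\ \sum_{y\in B}\sigma_y>(m^*-\tfrac\varepsilon2)|B|\Bigr)\le\e^{-c|B|}.
\]
\end{lemma}

\begin{proof}
The right derivative of the pressure at zero field is $m^*$. Hence there is $\zeta>0$ such that $\langle\e^{\zeta\sum_B\sigma}\rangle_B^+\le\e^{\zeta(m^*+\varepsilon/4)|B|}$ for all large cubes $B$. Expanding the exponential and using Griffiths' inequalities, we get
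\[
\bE\bigl[\e^{\zeta\sum_B\sigma}\,\big|\,\cC\bigr]\le\e^{-\zeta|\cC\cap B|}\,\langle\e^{\zeta\sum_B\sigma}\rangle_B^+ .
\]
Markov's inequality gives the claim with $c=\zeta\varepsilon/4$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

The parameters are chosen in the following order. We take $\varepsilon$ from Proposition~\ref{prop:fingers}, set $\eta=\varepsilon/300$, and fix $b$ and $K$ as in Section~\ref{sec:height}. Next comes a small $\delta>0$, and we use windows with $\delta L/2\le Kn\le\delta L$. Finally we choose a small $\kappa>0$, and let $N$ be a power of two with $\kappa L\le\log N\le2\kappa L$.

\subsection{A window occupied by the $+$ phase}

\begin{lemma}\label{lem:window}
If $\delta$ is small enough, then for all large $L$ there is a window, contained in $[L/4,3L/4+1]$, for which
\[
\bP\bigl(\bar H\ge(1-50\eta)n\bigr)\ge0.45 .
\]
\end{lemma}

\begin{proof}
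Pack $[L/4,3L/4]$ with consecutive windows, and pack each window with disjoint cubical arrays of $n^d$ blocks. The total number $\mathcal N$ of arrays is at least $c\,\delta^{-1}|\T|(Kn)^{1-d}$. To each block $x$ associate the symbol of the segment starting at $Kx$. Call an array \emph{pure} if at least $(1-\eta)n^d$ of its symbols equal $+1$, or at least that many equal $-1$. Let $\mathcal M$ be the number of arrays that are not pure.

By Lemma~\ref{lem:block} and \cite{LSS}, under $\bP^{++}$ the good blocks dominate a Bernoulli percolation whose parameter tends to one as $K\to\infty$. By \cite[Theorem~1.1]{DP}, if this parameter is close enough to one, then a box with $n^d$ sites contains an open cluster of at least $(1-\eta)n^d$ sites, with probability at least $1-\e^{-2c'n^{d-1}}$. We include this requirement in the choice of $K$. An array containing such a cluster of good blocks is pure. Therefore $\bE^{++}\e^{c'n^{d-1}\mathcal M}\le2^{\mathcal N}$. By \eqref{eq:density} and Jensen's inequality,
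\[
\frac{\bE\mathcal M}{\mathcal N}\le\frac{4\beta|\T|+\mathcal N}{c'n^{d-1}\mathcal N}\le C\delta+o(1)\le\eta
\]
for small $\delta$.

Some array is thus pure with probability at least $1-\eta$. In its window, lateral translation invariance gives $\bE|\sum_iy_i|\ge(1-3\eta)n$ for every column. By \eqref{eq:linear} and \eqref{eq:var}, $\bE|\bar H|\ge(1-5\eta)n$ for large $L$. Since $|\bar H|\le n$, it follows that $\bP(|\bar H|\ge(1-50\eta)n)\ge0.9$.

Reflecting the slab vertically and flipping all spins preserves $\mu^{+-}$. This map sends $\bar H$ to minus the corresponding variable of the mirror window. One of the two windows therefore has the required property.
\end{proof}

\subsection{The interface avoids the lowest quarter}

Let $\mathcal A$ be the event that $\cC$ contains no site in the layers $z\le L/4$.

\begin{proposition}\label{prop:avoid}
If $\kappa$ is small enough, then $\bP(\mathcal A)\ge1/3$ for all large $L$.
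\end{proposition}

\begin{proof}
Take the window $W$ of Lemma~\ref{lem:window}, and let $\mathcal G=\{\bar H\ge(1-50\eta)n\}$. Let $x$ be a site in a middle layer of $W$. Let $B=U\times W$ be a cube of side $Kn$ whose center is within distance one of $x$. On $\mathcal G\cap\{x\in\cC\}$, at least one of the following occurs:
\begin{enumerate}[label=(\roman*)]
\item $x\in\cC$ and $|\cC\cap B|<\varepsilon|B|$;
\item $|\cC\cap B|\ge\varepsilon|B|$ and $\sum_B\sigma>(m^*-\varepsilon/2)|B|$;
\item $\bar H_U-\bar H\le-\varepsilon n/4$.
\end{enumerate}
Indeed, if (i) and (ii) fail, then \eqref{eq:deficit} gives $\bar H_U\le(1-\varepsilon/2+3\eta)n$, and $53\eta\le\varepsilon/4$.

Events (i) and (ii) have probability at most $C\e^{-cL}$, by Proposition~\ref{prop:fingers} with $R=\lfloor Kn/3\rfloor$ and by Lemma~\ref{lem:dense}. The side of $U$ is at least $n$, so Proposition~\ref{prop:height} applies with a fixed $\alpha<0$. Thus (iii) has probability at most
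\[
\exp\{-|\alpha|\varepsilon n/4+C\alpha^2\log N\}\le\e^{-cL+C\kappa L}.
\]
None of these constants depends on $\kappa$. There are at most $\e^{2(d-1)\kappa L}$ sites $x$ in the layer. For small $\kappa$, a union bound shows that $\cC$ avoids this layer with probability at least $0.45-o(1)$. In that case it also avoids all lower layers.
\end{proof}

\subsection{Moving the wall}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
Let $j=\lfloor L/8\rfloor$ and $k=\lfloor L/4\rfloor$. For $\zeta\ge0$, let $P_\zeta$ be the Edwards--Sokal coupling for $\mu^{++}$, tilted by $\exp\{\zeta\sum_{u}\sigma_{(u,j)}\}$. For any site $x$ in layer $j$,
\[
\frac{\dd}{\dd\zeta}\log P_\zeta(\mathcal A)=|\T|\bigl(E_\zeta[\sigma_x\,|\,\mathcal A]-E_\zeta[\sigma_x]\bigr).
\]

Consider the slab $\T\times\{1,\dots,k\}$, with a $+$ bottom and with the field $\zeta$ on layer $j$. Let $\underline m(\zeta)$ and $\overline m(\zeta)$ be the magnetizations at $x$ when its top is free and $+$, respectively. Conditioning on $\cC$ and using Griffiths' inequalities, we get
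\[
E_\zeta[\sigma_x\,|\,\mathcal A]\ge\underline m(\zeta),\qquad E_\zeta[\sigma_x]\le\overline m(\zeta).
\]
By GHS, $\overline m-\underline m$ is nonincreasing in $\zeta$. By Lemma~\ref{lem:pure}, it is at most $C\e^{-cL}$ at $\zeta=0$. It is also at most $1-\tanh\zeta\le2\e^{-2\zeta}$. Its integral over $[0,\infty)$ is therefore at most $C\e^{-cL}$, after changing the constants.

As $\zeta\to\infty$, layer $j$ is frozen, and the edges above it are distributed according to $\phi_{L-j}$. On $\mathcal A$, this layer is not connected to the top. Moreover $P_0(\mathcal A)=\phi_L(\cD)\bP(\mathcal A)$. By Proposition~\ref{prop:avoid},
\[
\phi_{L-j}(\cD)\ge\tfrac13\,\phi_L(\cD)\exp\{-C\e^{-cL}|\T|\}.
\]
Since $N\ge\e^{\kappa L}$, \eqref{eq:finite} yields
\[
\tau_{L-\lfloor L/8\rfloor}-\tau_L\le C\e^{-cL}.
\]
Set $L_0=L$ and $L_{i+1}=L_i+\lfloor L_i/8\rfloor$. Since $\tau_L$ is nonincreasing, $\tau_{L_i}-\tau_{L_{i+1}}\le C\e^{-cL_i}$. Summing over $i$ proves the upper bound.

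For the lower bound, \eqref{eq:freeze}, \eqref{eq:int} and \eqref{eq:harnack} give
\[
\tau_L-\tau\ge\tau_L-\tau_{L+1}=2\int_\beta^\infty\sft_1^{L+1}(\lambda,0)\,\dd\lambda\ge2\beta\,\sft_1^{L+1}(2\beta,0)\ge\e^{-CL}.\qedhere
\]
\end{proof}

\subsection{The film}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda\ge\lw$, so that $\theta(\lambda,0)=\tau$. Subtract the second formula in \eqref{eq:int} for the slab from the same formula for the half-space. Since $\theta\le\theta_L$ and $\sfs_z^L\le\sfs_z$, we obtain
\[
2\int_0^h\sum_{z>L}\sfs_z(\lambda,h')\,\dd h'\le\theta_L(\lambda,0)-\tau\le\tau_{L-1}-\tau\le C\e^{-cL}.
\]
By \eqref{eq:leb}, $\sfs_z$ is nonincreasing in $h$. Hence
\begin{equation}\label{eq:s}
0\le\sfs_z(\lambda,h)\le\min\bigl(1,Ch^{-1}\e^{-cz}\bigr).
\end{equation}
Since $M_z=2\sfs_z-m_z^+$, this and \eqref{eq:plus} prove \eqref{eq:far}. Summing \eqref{eq:s} gives $\sum_z\sfs_z\le C\log(1/h)$. Then \eqref{eq:int} gives
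\begin{equation}\label{eq:theta}
\theta(\lambda,h)-\tau\le Ch\log(1/h).
\end{equation}

Now let $\lambda>\lw$. The function $\sft_1$ is nonincreasing in $\lambda$, and $\theta(\lw,h)\ge\theta(\lw,0)=\tau$. Therefore
\[
2(\lambda-\lw)\,\sft_1(\lambda,h)\le\theta(\lambda,h)-\theta(\lw,h)\le Ch\log(1/h).
\]
By \eqref{eq:harnack}, $2\sft_z\le\sqrt h\,\e^{Cz}$. The same bound holds at $\lambda=\beta$, because
\[
\sft_z(\beta,h)=\sft_{z+1}(\infty,h)\le\sft_{z+1}(2\beta,h)
\]
and $2\beta>\lw$. Since $M_z=m_z^+-2\sft_z$, this and \eqref{eq:plus} prove \eqref{eq:near}.

The bounds on $\ell(h)$ follow from \eqref{eq:near} and \eqref{eq:far}, as $m(h)\ge m^*$. For a constant $z_0$ and small $h$, we have $\sfs_z=m_z^+-\sft_z\ge m^*/2$ whenever $z_0\le z\le c\log(1/h)$. Thus $\sum_z\sfs_z$ lies between $c\log(1/h)$ and $C\log(1/h)$. By \eqref{eq:plus}, $\Gamma(h)=2\sum_z\sfs_z+O(1)$, which gives the bounds on the adsorption. Finally, \eqref{eq:int} and the monotonicity of $\sfs_z$ in $h$ give $\theta(\lambda,h)-\tau\ge2h\sum_z\sfs_z(\lambda,h)$. Together with \eqref{eq:theta}, this completes the proof.
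\end{proof}

\appendix

\section{Percolation estimates for the blocks}\label{app}

\subsection{Proof of Lemma~\ref{lem:block}}

Let $g=\lceil\sqrt{2K}\,\rceil$, and suppose that (a) holds for a block $x$. A site of one of its two segments belongs to the giant if and only if it is connected to distance $g$. The other sites of the segments belong to clusters of diameter less than $g$, which lie in the interior of the box.

Given the edges, the spins of these small clusters, relative to the spin of the giant, are independent fair signs. A small cluster can meet the segments of two blocks only if the blocks are neighbors; if both satisfy (a), their giants have the same spin. The states of the blocks are therefore determined by the edges in their boxes and by independent local randomness. By the domain Markov property, it is enough to show that $x$ is good with probability tending to one, uniformly in the boundary condition on $Kx+B_{4K}$.

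Condition (a) holds with probability tending to one by \ref{F1}. Fix one of the two segments, and let $\varphi$ be the fraction of its sites that are connected to distance $g$. Split the segment into its $10g$ residue classes modulo $10g$. Within a class, the boxes of radius $4g$ around the sites are disjoint. By monotonicity and \ref{F2}, the connection events in a class dominate independent events of probability $m^*-o(1)$. Each class has about $K/(10g)\to\infty$ sites. The expectation of $(m^*-\varphi)_+$ therefore tends to zero.

Let $s$ be the spin of the giant and $\bar Y$ the average of $Y$ over the segment. Given edges satisfying (a), the variable $s\bar Y/\rho$ has mean $\varphi$ and variance at most $g/K+1/(\rho^2K)$. Hence $s\bar Y/\rho\ge m^*-\eta$ with probability tending to one. On this event the symbol equals $s$. \qed

\subsection{Proof of Lemma~\ref{lem:count}}

Constants in this proof may depend on $b$, but not on $K$.

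\smallskip\noindent\textsc{Step 1: many bad cubes of one level.}
Unfolding the definition, a bad cube of level $j$ is the root of a binary tree of bad cubes, with $2^j$ bad blocks as leaves. The leaves lie within $n_1+\dots+n_j\le2n_j$ blocks of the root cube. Consequently, leaves descending from two cubes of the same level at distance at least $10$ are themselves at distance at least $10$. The number $a_j$ of possible trees with a given root satisfies $a_j\le(3b_j)^{2d}a_{j-1}^2$. Since $\sum_j2^{-j}\log b_j<\infty$, we have $a_j\le C^{2^j}$.

Among any $m$ cubes of level $j$, at least $m/19^d$ are at mutual distance at least $10$. Lemma~\ref{lem:block} and a union bound over their trees give
\begin{equation}\label{eq:cubes}
\bP^{++}(\text{$m$ given cubes of level $j$ are all bad})\le q_K^{2^jm},\qquad q_K=(Cp_K)^{19^{-d}},
\end{equation}
provided that $Cp_K<1$.

\smallskip\noindent\textsc{Step 2: counting.}
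Let $\cT_j$ be the set of cubes of level $j$ in the window that are bad together with all their ancestors up to level $J$. Thus $\cU=\cT_0$. Fix integers $m_0,\dots,m_J\ge0$, and let $M=\max_j2^jm_j$.

We count the possible values of $(\cT_j)_j$ with $|\cT_j|=m_j$, starting from the top level. Using $\binom{AB}{m}\le A^m\e^B$, their number is at most
\[
\binom{L|\T|}{m_J}\prod_{j<J}\binom{b_{j+1}^dm_{j+1}}{m_j}
\le\e^{|\T|}L^{m_J}\prod_{j<J}\e^{m_{j+1}}b_{j+1}^{dm_j}\le\e^{|\T|}C^M .
\]
The last inequality uses $m_j\le2^{-j}M$ and $2^J\ge\log L$. Each value has probability at most $q_K^M$, by \eqref{eq:cubes} at a level where the maximum is attained. For given $M$, there are at most $\prod_j(1+2^{-j}M)\le\e^{2M}$ sequences $(m_j)$. Since $|\cU|=m_0\le M$,
\[
\bE^{++}\e^{|\cU|}\le\e^{|\T|}\sum_{M\ge0}(\e^3Cq_K)^M\le2\e^{|\T|}
\]
for $K$ large enough. \qed

\end{document}
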